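\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,scale={0.74,0.77},marginratio={1:1}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\E}{\mathrm E}
\newcommand{\Var}{\operatorname{\mathbb Var}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\sU}{\mathscr U}
\newcommand{\sfT}{\mathsf T}
\newcommand{\dd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
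\newcommand{\oP}{o_{\bbP}(1)}

\title{The 2d nonlinear stochastic heat equation at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 2d stochastic heat equation with noise coefficient $\sigma(u)$ at its critical point, which so far was understood only for linear $\sigma$. When $\sigma$ has an asymptote $u+a$, the scaling limit is decided by the intercept $a$. For $a=0$ it is the critical 2d Stochastic Heat Flow. For $a>0$ it is a new measure-valued process, whose Laplace functional we compute. For $a<0$ it is either deterministic or, if $\sigma$ lies above its asymptote, a Stochastic Heat Flow on top of a frozen background. We also prove Edwards-Wilkinson fluctuations, with explicit variance, in the whole quasi-critical regime. The proofs combine an approximate duality with two martingale arguments across scales.
\end{abstract}

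\maketitle

\section{Introduction}

Dimension two is critical for the stochastic heat equation. If the noise acts linearly, the solution is the partition function of a directed polymer, and its phase transition is known in detail. This paper is about the transition for the \emph{nonlinear} equation
\begin{equation}\label{eq:SHE}
 \dd u_t(x)=\tfrac12\Delta u_t(x)\,\dd t+\beta_\eps\,\sigma(u_t(x))\,\dd W_\eps(t,x),\qquad t>0,\ x\in\R^2 .
\end{equation}
It has two ingredients.
\begin{itemize}
\item The noise $\dd W_\eps$ is space-time white noise, mollified in space on scale $\eps$ by a smooth, compactly supported probability density. Its spatial covariance is $R_\eps=\eps^{-2}R(\cdot/\eps)$, where $R\ge0$ has integral one and is supported in a ball $B$ centered at $0$.
\item The function $\sigma:[0,\infty)\to[0,\infty)$ is Lipschitz, with any Lipschitz constant, and
\begin{equation}\label{eq:sigma}
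 \sigma(0)=0,\qquad \sigma>0\ \text{on }(0,\infty),\qquad a:=\lim_{u\to\infty}\big(\sigma(u)-u\big)\in[-\infty,\infty).
\end{equation}
\end{itemize}
The slope of the asymptote is set to one, since any other slope can be absorbed in $\beta_\eps$. For bounded $u_0\ge0$, equation \eqref{eq:SHE} has a unique mild It\^o solution, which is non-negative \cite{Da99,CH19}. We look for the limit of the random measure $u_t(x)\,\dd x$ as $\eps\downarrow0$.

\subsubsection*{Notation}
We write $g_t$ for the heat kernel of $\frac12\Delta$, $P_t$ for its semigroup, and $\la f,h\ra=\int fh$. The filtration of the noise is $(\cF_t)$, and $[\cM]$ is the quadratic variation of a martingale $\cM$. A term $\oP$ vanishes in probability. We set $T:=\eps^{-2}$ and abbreviate $\beta=\beta_\eps$. By \eqref{eq:sigma} we can fix $C_0$ such that $\sigma(u)\le u+C_0$.

\subsection{The phase transition}
The relevant scale is $\beta^2\sim 4\pi\hat\beta^2/\log T$. For $\sigma(u)=u$ the critical point is $\hat\beta=1$ \cite{CSZ17}. We measure the distance from it by
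\[
 \Theta=\Theta_\eps:=\frac{4\pi}{\beta^2}-\log T,\qquad \bar\Theta:=\max\{\Theta,1\},
\]
and we work in two regimes.
\begin{itemize}
\item The \emph{critical window} with parameter $\theta\in\R$ is
\begin{equation}\label{eq:critical}
 \beta^2=\frac{4\pi}{\log T}\Big(1+\frac{\theta+c_R}{\log T}\Big),
\end{equation}
where $c_R=2\gamma_{\rm EM}-2\log2+2\iint R(x)R(x')\log|x-x'|\,\dd x\,\dd x'$. Here $\Theta$ stays bounded.
\item The \emph{quasi-critical regime}, introduced for directed polymers by Caravenna, Cottini and Rossi \cite{CCR}, is
\begin{equation}\label{eq:quasi}
 1\ll\Theta\ll\log T .
\end{equation}
\end{itemize}

In the critical window the linear model converges to the \emph{critical 2d Stochastic Heat Flow} (SHF) $\sZ^\theta_{s,t}(\dd x,\dd y)$, constructed by Caravenna, Sun and Zygouras \cite{CSZ23}. We use the following form of this result, due to Tsai \cite{Ts24}.
\begin{itemize}
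\item[(T)] Under \eqref{eq:critical} and for $\sigma(u)=u$, the fundamental solution of \eqref{eq:SHE} converges in law to $\sZ^\theta$. The convergence holds in the space of continuous functions of $s\le t$ with values in the measures on $\R^2\times\R^2$, locally uniformly for the vague topology.
\end{itemize}
We write $\sZ^\theta_{s,t}(\varphi,\varphi')$ for the integral of $\varphi\otimes\varphi'$, and $\sZ^\theta_t(\dd y):=\sZ^\theta_{0,t}(\R^2,\dd y)$. In the quasi-critical regime, polymer partition functions have Gaussian fluctuations of order $\Theta^{-1/2}$ \cite{CCR}.

For nonlinear $\sigma$, the known results are sub-critical. Dunlap and Gu \cite{DG22} found the limiting one-point law when $\hat\beta\,\mathrm{Lip}(\sigma)<1$. Dunlap and Graham \cite{DGr1,DGr2} extended this to the regime that they call $L^2$-subcritical. Edwards-Wilkinson fluctuations were proved by Tao \cite{Ta24} and by Dunlap and Graham \cite{DGr3}. Their extension to the quasi-critical regime is raised as a problem in \cite{CCR}. To our knowledge, no scaling limit was known in either of the regimes \eqref{eq:critical}, \eqref{eq:quasi}.

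\subsection{Main results}
Our first theorem shows that, in the critical window, the only feature of $\sigma$ which survives is the intercept $a$. Random measures converge for the vague topology, jointly at finitely many times.

\begin{theorem}[Critical scaling limits]\label{th:main}
Assume \eqref{eq:sigma} and \eqref{eq:critical}, and let $u_0\equiv1$. If $-1<a<0$, assume moreover that
\begin{equation}\label{eq:above}
 \sigma(u)\ge u+a\qquad\text{for all }u\ge0 .
\end{equation}
Then, as $\eps\downarrow0$,
\[
 u_t(x)\,\dd x\ \xrightarrow{\ d\ }\
 \begin{cases}
 \sU^{\theta,a}_t(\dd x)&\text{if }a>0,\\
 \sZ^\theta_t(\dd x)&\text{if }a=0,\\
 |a|\,\dd x+(1-|a|)\,\sZ^\theta_t(\dd x)&\text{if }-1<a<0,\\
 \dd x&\text{if }-\infty\le a\le-1,
 \end{cases}
\]
where $\sU^{\theta,a}$ is the process described in Theorem~\ref{th:branching}.
\end{theorem}

Condition \eqref{eq:above} is automatic when $\sigma$ is convex or $\mathrm{Lip}(\sigma)\le1$. In particular, the theorem covers every $\sigma$ in \eqref{eq:sigma} on the boundary $\hat\beta\,\mathrm{Lip}(\sigma)=1$ of the region studied in \cite{DG22}. For instance, $u\tanh u$ leads to the SHF, $u^2/(u+1)$ leads to a deterministic limit, and $u+u/(u+1)$ leads to a new one.

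We call the new limit the \emph{branching Stochastic Heat Flow}. It can be built from any bounded continuous initial condition.

\begin{theorem}[Branching Stochastic Heat Flow]\label{th:branching}
Assume \eqref{eq:sigma} with $a\ge0$ and \eqref{eq:critical}. Let $u_0\ge0$ be bounded and continuous. Then $u_t(x)\,\dd x$ converges in distribution to a measure-valued process $\sU_t=\sU^{\theta,a}_t$, whose law is given as follows. For $0<t_1<\dots<t_n=t$ and $0\le\varphi_j\in C_c(\R^2)$,
\begin{equation}\label{eq:Laplace}
 \bbE\Big[\rme^{-\sum_j\sU_{t_j}(\varphi_j)}\Big]
 =\bbE\Big[\exp\Big(-\sum_j\sZ^\theta_{t-t_j,t}(\varphi_j,u_0)-a\,\cM_t-\frac{a^2}2[\cM]_t\Big)\Big],
\end{equation}
where $\cM$ is the continuous martingale
\[
 \cM_r:=\sum_{j:\,t-t_j\le r}\big\{\sZ^\theta_{t-t_j,r}(\varphi_j,1)-\la\varphi_j,1\ra\big\},\qquad 0\le r\le t .
\]
For $a=0$, the process $\sU$ has the law of $\sZ^\theta_{0,t}(u_0,\cdot)$.
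\end{theorem}

\begin{remark}[The limit is new]
Take $u_0\equiv b$ and $n=1$. Expanding \eqref{eq:Laplace} to second order in $\varphi$ gives
\[
 \Var[\sU^{\theta,a}_t(\varphi)]=(b^2+2ab)\,\Var[\sZ^\theta_t(\varphi)] .
\]
Thus for $a>0$ the limit is not linear in its initial condition. The second moment formula \cite{BC98,GQT21} gives $\Var[\sZ^{\theta}_t(\varphi)]\sim4\pi t\|\varphi\|_2^2/\log\frac1t$ as $t\downarrow0$, for every $\theta$. Hence, for $b=1$ and $a>0$, the process $\sU^{\theta,a}$ differs in law from $(1-c)\,\dd x+c\,\sZ^{\theta'}$ for all $\theta'\in\R$ and $c\in[0,1]$.
\end{remark}

Our last theorem answers the question from \cite{CCR} for this class of equations.

\begin{theorem}[Quasi-critical Edwards-Wilkinson fluctuations]\label{th:EW}
Let $\sigma$ and $u_0$ be as in Theorem~\ref{th:main}, and assume \eqref{eq:quasi}. For all $t>0$ and $\varphi\in C_c(\R^2)$,
\[
 \sqrt\Theta\,\la u_t-1,\varphi\ra\ \xrightarrow{\ d\ }\ \mathcal N\big(0,\,\mathfrak c(a)\,v_{t,\varphi}\big),
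\]
where
\[
 v_{t,\varphi}:=4\pi\int_0^t\|P_s\varphi\|_2^2\,\dd s,\qquad
 \mathfrak c(a):=\begin{cases}1+2a&\text{if }a\ge0,\\ (1+a)_+^2&\text{if }a\le0.\end{cases}
\]
\end{theorem}

\subsection{Strategy of the proof and comparison with the literature}
We begin with a heuristic explanation, which the proofs do not rely on. In the sub-critical theory \cite{DG22,DGr1}, the effective noise variance $H(q,b)$ at logarithmic scale $q<1$ and local density $b$ solves
\begin{equation}\label{eq:PDE}
 \partial_qH=\tfrac12H\,\partial_b^2H,\qquad H(0,b)=\sigma(b)^2 .
\end{equation}
The critical point is the blow-up time $q=1$. A solution of the form $h(b)/(1-q)$ must have $h''=2$ wherever $h>0$. If $h(0)=0$ and $\sqrt{h}$ has asymptote $b+a$, the natural candidates are $h=b^2+2ab$ for $a\ge0$ and $h=(b+a)_+^2$ for $a\le0$. Their values at $b=1$ give $\mathfrak c(a)$.

The sub-critical proofs use contraction estimates in $L^2$, whose constants blow up at $q=1$. The known derivations of the SHF \cite{CSZ23,Ts24} use closed formulas for moments, which \eqref{eq:SHE} does not have; see \cite{DHP26,Su26} for further derivations. We proceed in a different way.

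\emph{Duality.} We test $u$ against an independent solution of the linear equation. The diverging second moments then cancel, and the remaining error only involves \emph{first} moments of $u$. The method follows Mytnik's duality for superprocesses in a random environment \cite{My96}. Indeed, for $\eps>0$, the factor $\exp(-a\cM-\frac12a^2[\cM])$ in \eqref{eq:Laplace} is the Girsanov density which adds the drift $-a\beta^2\psi\,(R_\eps*\psi)$ to the linear equation for $\psi$. The result is the log-Laplace equation of a branching system, which explains our name for $\sU$.

\emph{Local extinction for $a\ge0$.} The duality error vanishes once $u_t(x)\to0$ in probability. This is delicate, because $\sigma(u)$ may be far below $u$ on a bounded set, and a single zero of $\sigma$ can change the conclusion. We follow the martingale $s\mapsto P_su_{t-s}(x)$, as in \cite{DG22}. We show that the best convex lower bound on its diffusivity is a weak supersolution of \eqref{eq:PDE}, and that such a supersolution cannot be integrable up to $q=1$.

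\emph{A sign for $a<0$.} Here the error has no reason to be small pointwise. We prove that its average is asymptotically non-positive. Otherwise the same martingale would accumulate infinite quadratic variation in a bounded interval.

\subsection{Relevant context and future perspectives}
The SHF is the subject of a large literature, which now includes its martingale structure \cite{Na25} and the associated KPZ process \cite{B+26}. Theorem~\ref{th:main} shows that it is one point in a family of critical limits, and that a bounded perturbation of $\sigma$ can move the limit along this family.

Some cases remain open. We do not treat $a=+\infty$. For $a<0$ we only consider constant initial conditions, and for $-1<a<0$ we need \eqref{eq:above}, which we believe to be unnecessary. It would also be natural to decide whether $\sU^{\theta,a}$ dies out in finite time when its initial mass is finite, as super-Brownian motion does.

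\subsection{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:proofs} derives the three theorems from Propositions~\ref{prop:duality}--\ref{prop:coupling}.
\item Section~\ref{sec:moments} contains moment bounds, and proves Proposition~\ref{prop:linear}.
\item Sections~\ref{sec:extinction} and~\ref{sec:coupling} prove Propositions~\ref{prop:extinction} and~\ref{prop:coupling}.
\item Appendix~\ref{app} proves Proposition~\ref{prop:duality}.
\end{itemize}

\section{Proof of Theorems~\ref{th:main}, \ref{th:branching} and~\ref{th:EW}}\label{sec:proofs}

\subsection{First step}
Let $\varphi$ be continuous, with compact support or Gaussian decay. Let $\psi$ solve the linear equation, that is \eqref{eq:SHE} with $\sigma(u)=u$, started from $\psi_0=\varphi$ and driven by an \emph{independent} copy of the noise. Its total mass defines a continuous martingale $\cM^\eps_r:=\la\psi_r-\varphi,1\ra$, with
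\[
 [\cM^\eps]_r=\int_0^r\nu_s(\R^4)\,\dd s,\qquad
 \nu_s(\dd x,\dd x'):=\beta^2R_\eps(x-x')\,\psi_s(x)\psi_s(x')\,\dd x\,\dd x' .
\]
For $k\in\R$ we set
\[
 f_k(u,u'):=\sigma(u)\sigma(u')-(u-k)(u'-k).
\]

\begin{proposition}[Approximate duality]\label{prop:duality}
Let $\Phi:\R^2\to\mathbb C$ be smooth, with derivatives of polynomial growth. Let $Y$ be bounded and $\cF_{s_0}$-measurable. For $s_0\le s\le t$ define
\[
 D(s):=\bbE\big[Y\,\Phi\big(\la u_s-k,\psi_{t-s}\ra,[\cM^\eps]_{t-s}\big)\big].
\]
Then, with the derivatives of $\Phi$ evaluated at the same point,
\begin{equation}\label{eq:duality}
 D'(s)=\bbE\Big[Y\int\Big\{\tfrac12\,\partial_1^2\Phi\cdot f_k\big(u_s(x),u_s(x')\big)-\partial_2\Phi\Big\}\,\nu_{t-s}(\dd x,\dd x')\Big].
\end{equation}
The same identity holds if further test functions are added to $\psi$ at deterministic times, on each interval between these times. In that case $\cM^\eps$ is the martingale part of the total mass.
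\end{proposition}

Let $v$ be the solution of the linear equation with $v_0\equiv1$, driven by the \emph{same} noise as $u$. Applying \eqref{eq:duality} to $v$, with $k=0$, shows that
\begin{equation}\label{eq:selfdual}
 \la v_t-1,\varphi\ra\overset{d}{=}\cM^\eps_t .
\end{equation}

\subsection{Second step}
We need three estimates. Unless stated otherwise, they hold in both regimes \eqref{eq:critical} and \eqref{eq:quasi}, for fixed $t>0$ and $\varphi\in C_c(\R^2)$.

\begin{proposition}[Linear equation]\label{prop:linear}
We have $\sup_{r\le t}\bbE\big[|\nu_r|(\R^4)\big]\le C/\bar\Theta$. In the quasi-critical regime, $\Theta\,[\cM^\eps]_t\to v_{t,\varphi}$ in $L^2$.
\end{proposition}

\begin{proposition}[Vanishing error for $a\ge0$]\label{prop:extinction}
Let $a\ge0$ and let $u_0\ge0$ be bounded. The quantity
\[
 \delta_\eps(s):=\sup_{x-x'\in\eps B}\bbE\big|f_{-a}\big(u_s(x),u_s(x')\big)+a^2\big|
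\]
is bounded uniformly in $\eps$ and $s$, and it tends to $0$ for every $s>0$.
\end{proposition}

\begin{proposition}[$L^2$ approximation for $a<0$]\label{prop:coupling}
Let $a<0$ and $u_0\equiv1$, and assume \eqref{eq:above} if $a>-1$. Set $k:=\min\{|a|,1\}$ and $w:=k+(1-k)v$. Then
\[
 \bar\Theta\;\bbE\big[\la u_t-w_t,\varphi\ra^2\big]\longrightarrow0 .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{th:branching}}
Start $\psi$ from zero and add $\varphi_j$ to it at time $t-t_j$, for each $j$. Consider
\[
 D(s):=\bbE\Big[\exp\Big(-\sum_{j:\,t_j<s}\la u_{t_j}+a,\varphi_j\ra-\la u_s+a,\psi_{t-s}\ra-\frac{a^2}2[\cM^\eps]_{t-s}\Big)\Big].
\]
This function is continuous on $[0,t]$, and the exponential is at most one. Between the times $t_j$ we apply \eqref{eq:duality} with $k=-a$ and $\Phi(y,z)=\rme^{-y-a^2z/2}$ for $y,z\ge0$. The term in braces equals $\frac12\Phi\cdot(f_{-a}+a^2)$. Since $u$ and $\psi$ are independent,
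\[
 |D(t)-D(0)|\le\frac12\int_0^t\delta_\eps(s)\,\bbE\big[\nu_{t-s}(\R^4)\big]\,\dd s\longrightarrow0
\]
by Propositions~\ref{prop:linear} and~\ref{prop:extinction}. (The bound on $\nu$ extends to several test functions by Cauchy-Schwarz.) Cancelling the factor $\exp(-a\sum_j\la\varphi_j,1\ra)$, we obtain
\begin{equation}\label{eq:prelimit}
 \bbE\Big[\rme^{-\sum_j\la u_{t_j},\varphi_j\ra}\Big]
 =\bbE\Big[\rme^{-\la u_0,\psi_t\ra-a\cM^\eps_t-\frac{a^2}2[\cM^\eps]_t}\Big]+o(1).
\end{equation}

It remains to pass to the limit on the right. For $\omega(x)=\cosh x_1+\cosh x_2$, the process $\rme^{-r/2}\la\psi_r,\omega\ra$ is a non-negative martingale between the times $t-t_j$. By Doob's inequality,
\[
 \bbP\Big(\sup_{r\le t}\int_{|x|>L}\psi_r(x)\,\dd x>\eta\Big)\le C\eta^{-1}\rme^{-L/2}
\]
uniformly in $\eps$. Together with (T), this shows that $(\la u_0,\psi_t\ra,\cM^\eps)$ converges in law in $\R\times C([0,t])$ to $(\sum_j\sZ^\theta_{t-t_j,t}(\varphi_j,u_0),\cM)$. The martingales $\cM^\eps$ are bounded in $L^2$, so $\cM$ is a continuous martingale.

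When continuous martingales converge in law, they converge jointly with their quadratic variations \cite[Corollary~VI.6.29]{JS03}. Since $[\cM]$ is a function of $\cM$, this convergence is also joint with $\la u_0,\psi_t\ra$. The exponential on the right of \eqref{eq:prelimit} is bounded, because $\cM^\eps_t\ge-\sum_j\la\varphi_j,1\ra$. Its expectation therefore converges to the right side of \eqref{eq:Laplace}.

The measures $u_t(x)\,\dd x$ are tight, since $\bbE[u_t(x)]\le\|u_0\|_\infty$. Hence they converge, and \eqref{eq:Laplace} holds. For $a=0$ the limit is the same as for $\sigma(u)=u$. By (T) and a first moment bound on the contribution of distant starting points, that limit is $\sZ^\theta_{0,t}(u_0,\cdot)$. \qed

\subsection{Proof of Theorem~\ref{th:main}}
For $a\ge0$ apply Theorem~\ref{th:branching}. For $a<0$ apply Proposition~\ref{prop:coupling}, and recall that $v_t(x)\,\dd x$ converges to $\sZ^\theta_t$. \qed

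\subsection{Proof of Theorem~\ref{th:EW}}
Write $\mathsf v=v_{t,\varphi}$. A continuous martingale is a time change of a Brownian motion, so Proposition~\ref{prop:linear} implies $\sqrt\Theta\,\cM^\eps_t\to\mathcal N(0,\mathsf v)$. For $a<0$ the theorem then follows from \eqref{eq:selfdual} and Proposition~\ref{prop:coupling}.

Let $a\ge0$ and $\xi\in\R$. Take $\chi\in C^\infty_c(\R)$ such that $\chi(z)=\rme^{\xi^2a^2z/2}$ on $[0,\mathsf v+1]$. We apply \eqref{eq:duality} with $k=-a$, $Y=1$ and
\[
 \Phi(y,z)=\exp\big(i\xi\sqrt\Theta\,\{y-(1+a)\la\varphi,1\ra\}\big)\,\chi(\Theta z).
\]
Replacing $f_{-a}$ by $-a^2$ changes $D'(s)$ by at most $C\delta_\eps(s)$, by Proposition~\ref{prop:linear}. After this replacement, the term in braces does not depend on $(x,x')$, is $O(\Theta)$, and vanishes when $\Theta z\le\mathsf v+1$. Therefore
\[
 |D(t)-D(0)|\le C\int_0^t\delta_\eps(s)\,\dd s+C\,\bbE\big[(\Theta[\cM^\eps]_t-\mathsf v-1)_+\big]\longrightarrow0 .
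\]
Now $D(t)$ is the characteristic function of $\sqrt\Theta\,\la u_t-1,\varphi\ra$ at $\xi$, while
\[
 D(0)=\bbE\Big[\rme^{i\xi(1+a)\sqrt\Theta\,\cM^\eps_t}\,\chi(\Theta[\cM^\eps]_t)\Big]\longrightarrow\rme^{-\frac12\xi^2\{(1+a)^2-a^2\}\mathsf v}.
\]
Since $(1+a)^2-a^2=1+2a$, the proof is complete. \qed

\section{Moment bounds and proof of Proposition~\ref{prop:linear}}\label{sec:moments}

The field $u_{\eps^2t}(\eps x)$ solves \eqref{eq:SHE} with the same $\beta$ and with $R$ in place of $R_\eps$. From now on we use these \emph{microscopic variables}, except where we say otherwise. Macroscopic times are then of order $T$. The \emph{level} of a time $s$ is
\[
 \ell(s):=\frac{\beta^2}{4\pi}\log(1+s).
\]
For fixed $t>0$ we have
\begin{equation}\label{eq:level}
 1-\ell(tT)=\frac{\beta^2}{4\pi}\big(\Theta-\log t+o(1)\big).
\end{equation}

\subsection{Second moments}
Let $X$ be the diffusion with generator $\Delta$, that is, the difference of two Brownian motions. Set
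\[
 A_t:=\beta^2\int_0^tR(X_s)\,\dd s,\qquad e_t(y):=\E_y[\rme^{A_t}].
\]
The Feynman-Kac formula gives $\bbE[v_t(x)v_t(x+y)]=e_t(y)$ and, with $\check\varphi(x)=\varphi(-x)$,
\begin{equation}\label{eq:FK}
 \int\bbE[\psi_r(x)\psi_r(x+y)]\,\dd x=\E_y\big[\rme^{A_r}(\varphi*\check\varphi)(X_r)\big].
\end{equation}
Iterating the It\^o isometry and using $0\le\sigma(u)\le u+C_0$, we also get
\begin{equation}\label{eq:second}
 \bbE\big[\sigma(u_t(x))\,\sigma(u_t(x+y))\big]\le(\|u_0\|_\infty+C_0)^2\,e_t(y).
\end{equation}

For a function of time we write $\hat h:=\lambda\int_0^\infty\rme^{-\lambda t}h(t)\,\dd t$, where $0<\lambda\le1$. On bounded sets, the kernel of $(\lambda-\Delta)^{-1}$ equals $\frac1{4\pi}\log\frac1\lambda+O(1+|\log|y||)$. Hence
\begin{equation}\label{eq:green}
 \beta^2(\lambda-\Delta)^{-1}(Rh)(y)=\ell(1/\lambda)\,\la R,h\ra+O\big(\beta^2\sup\nolimits_B|h|\big),\qquad y\in B .
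\end{equation}

\begin{lemma}[Second moment]\label{lem:second}
The following hold uniformly in $y\in B$.
\begin{itemize}
\item[(a)] If $\beta\to0$, $t\to\infty$ and $(1-\ell(t))/\beta^2\to+\infty$, then $(1-\ell(t))\,e_t(y)\to1$.
\item[(b)] In both regimes, if $\lambda=\Lambda/T$ with $\Lambda$ a large constant, then $\beta^2\hat e(y)\le C/\bar\Theta$. Consequently $\beta^2e_{tT}(y)\le C_t/\bar\Theta$ for each $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\hat e=\sum_{n\ge0}\{\beta^2(\lambda-\Delta)^{-1}R\}^n1$, and the operator in braces is positive. Applying \eqref{eq:green} with $h=1$ to each factor gives
\[
 \frac1{1-\ell(1/\lambda)+C\beta^2}\le\hat e(y)\le\frac1{1-\ell(1/\lambda)-C\beta^2},
\]
provided the last denominator is positive. Part (b) follows from \eqref{eq:level} and from the monotonicity of $t\mapsto e_t(y)$.

For (a), take $\lambda=c/t$. The non-decreasing functions $r\mapsto(1-\ell(t))\,e_{rt}(y)$ have Laplace transforms converging to $1/c$, for every $c>0$. Hence they converge to $1$ at every $r>0$.
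\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}
In this subsection we use macroscopic variables. By \eqref{eq:FK}, applied to $|\varphi|$, we have $\bbE[|\nu_r|(\R^4)]\le\beta^2\|\varphi\|_2^2\sup_Be_{rT}$. The first claim thus follows from Lemma~\ref{lem:second}(b).

Assume now \eqref{eq:quasi}. Both $[\cM^\eps]_t$ and $v_{t,\varphi}$ are quadratic forms in $\varphi$, so we may take $\varphi\ge0$. By \eqref{eq:selfdual}, the It\^o isometry and Lemma~\ref{lem:second},
\begin{equation}\label{eq:variance}
\begin{split}
 \Theta\,\bbE[(\cM^\eps_r)^2]&=\Theta\beta^2\int_0^r\dd s\iint P_{r-s}\varphi(x)\,P_{r-s}\varphi(x')\,R_\eps(x-x')\,e_{sT}\big(\tfrac{x-x'}\eps\big)\,\dd x\,\dd x'\\
 &\longrightarrow v_{r,\varphi}.
\end{split}
\end{equation}
We claim that the joint fourth cumulants satisfy
\begin{equation}\label{eq:cumulant}
 0\le\kappa_4(\cM^\eps_{r_1},\dots,\cM^\eps_{r_4})\le C\,\Theta^{-3}\qquad\text{for }r_1,\dots,r_4\le t .
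\end{equation}

Let us first conclude from \eqref{eq:cumulant}. Fix a partition of $[0,t]$. Call $\Delta_i$ the increments of $\sqrt\Theta\,\cM^\eps$ and $d_i$ those of $r\mapsto v_{r,\varphi}$. By \eqref{eq:variance} and \eqref{eq:cumulant},
\[
 \bbE\Big[\sum_i\Delta_i^2\Big]\to v_{t,\varphi},\qquad\Var\Big[\sum_i\Delta_i^2\Big]\to2\sum_id_i^2,\qquad\sum_i\bbE[\Delta_i^4]\to3\sum_id_i^2 .
\]
Orthogonality and the Burkholder inequality give $\bbE[(\Theta[\cM^\eps]_t-\sum_i\Delta_i^2)^2]\le C\sum_i\bbE[\Delta_i^4]$. Since $\sum_id_i^2$ vanishes with the mesh, we obtain $\Theta[\cM^\eps]_t\to v_{t,\varphi}$ in $L^2$.

To prove \eqref{eq:cumulant} we expand in collisions, as in \cite{GQT21,CSZ23,CCR}. Let $Z=(Z^1,\dots,Z^4)$ be independent Brownian motions, each started from the measure $\varphi(x)\,\dd x$. For a pair $\alpha=\{i,j\}$ put $x_\alpha=x^i-x^j$, $V_\alpha(x)=R_\eps(x_\alpha)$ and $A^\alpha_r=\beta^2\int_0^rV_\alpha(Z_s)\,\dd s$. By Feynman-Kac, the cumulant is the integral of
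\[
 \sum_{\text{connected graphs on }\{1,\dots,4\}}\ \ \prod_{\text{edges }\alpha=\{i,j\}}\big(\rme^{A^\alpha_{r_i\wedge r_j}}-1\big).
\]
It is therefore non-negative, and it is largest when all $r_i=t$. Expand the exponentials, order the integration times, and group consecutive repetitions of the same pair. A connected graph has at least three edges, so there are at least three groups. Hence
\begin{equation}\label{eq:expansion}
 \kappa_4\le\sum_{n\ge3}\ \sum_{\alpha_1\ne\alpha_2,\,\dots,\,\alpha_{n-1}\ne\alpha_n}\big\la\varphi^{\otimes4},\,\mathsf Q_{\alpha_1}\mathsf U_{\alpha_1}\cdots\mathsf Q_{\alpha_n}\mathsf U_{\alpha_n}1\big\ra,
\end{equation}
where
\[
 \mathsf Q_\alpha h(x)=\beta^2\,\E_x\!\int_0^t(V_\alpha h)(Z_s)\,\dd s,\qquad
 \mathsf U_\alpha h(x)=h(x)+\beta^2\,\E_x\!\int_0^t\rme^{A^\alpha_s}(V_\alpha h)(Z_s)\,\dd s .
\]

We use the weights $\mathcal W_\alpha(x):=1+\sum_{\alpha'\ne\alpha}(\eps+|x_{\alpha'}|)^{-1}$. On the support of $V_\alpha$, moving both particles of $\alpha$ to their midpoint changes $\mathcal W_\alpha$ by a bounded factor. The motion of this midpoint and of the other two particles is independent of the difference $Z_\alpha$. Moreover, a centered planar Gaussian $\mathcal N_s$ with variance of order $s$ satisfies
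\[
 \E\big[(\eps+|z+\mathcal N_s|)^{-1}\big]\le C\,(\eps+|z|+\sqrt s\,)^{-1}.
\]
These facts and Lemma~\ref{lem:second}(b) give, on the support of $V_\alpha$,
\[
 \mathsf U_\alpha\mathcal W_\alpha\le C\,\sup\nolimits_Be_{tT}\cdot\mathcal W_\alpha\le\frac{C}{\beta^2\Theta}\,\mathcal W_\alpha .
\]
They also give, for all $x$,
\[
 \mathsf Q_\alpha\mathcal W_\alpha(x)\le C\beta^2\int_0^t\frac{\rme^{-|x_\alpha|^2/(C(\eps^2+s))}}{(\eps^2+s)^{3/2}}\,\dd s\le\frac{C\beta^2}{\eps+|x_\alpha|}.
\]
The last expression is at most $C\beta^2\mathcal W_{\alpha'}(x)$ for every $\alpha'\ne\alpha$, and it is integrable against $\varphi^{\otimes4}$ uniformly in $\eps$. So the $n$-th term in \eqref{eq:expansion} is at most $(C/\Theta)^n$, and \eqref{eq:cumulant} follows. \qed

\subsection{Conditional moments}
We return to microscopic variables. Fix a point $(t,x)$. For a \emph{lag} $s\in[0,t]$ define
\[
 M_s=M_s(t,x):=P_su_{t-s}(x)=\bbE[u_t(x)\,|\,\cF_{t-s}].
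\]
As $s$ decreases, this is a non-negative continuous martingale which ends at $M_0=u_t(x)$. Its quadratic variation has density
\[
 \gamma_s=\beta^2\iint g_s(x-y)\,g_s(x-y')\,R(y-y')\,\sigma(u_{t-s}(y))\,\sigma(u_{t-s}(y'))\,\dd y\,\dd y' .
\]
We write $\|\cdot\|_{p|r}$ for the $L^p$ norm conditionally on $\cF_r$. Lags with level below one behave sub-critically, however rough the solution is at the conditioning time.

\begin{lemma}[Sub-critical lags]\label{lem:cond}
For every $q_0<1$ there are $p\in(2,4]$ and $C<\infty$ such that the following hold for small $\beta$.
\begin{itemize}
\item[(a)] If $S\le t$ and $\ell(S)\le q_0$, then $\|u_t(x)\|_{p|t-S}\le C(1+M_S)$.
\item[(b)] If $2S\le t$, $\ell(2S)\le q_0$ and $s\le s'\le S$, then
\begin{align*}
 \|\gamma_s\|_{p/2\,|\,t-2S}&\le \frac{C\beta^2}{1+s}\,(1+M_{2S})^2,\\
 \|M_s-M_{s'}\|_{p|t-2S}&\le C\sqrt{\ell(s')-\ell(s)}\;(1+M_{2S}).
\end{align*}
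\end{itemize}
\end{lemma}

\begin{proof}
Choose $p$ with $(p-1)q_0<1$. Shift time so that we condition on $\cF_0$. Put $\tilde u=u+C_0$ and $m_r=P_r\tilde u_0$. The probability density $y\mapsto g_s(x-y)\,m_{r-s}(y)/m_r(x)$ is a mixture of Gaussians of variance $s(r-s)/r$. Therefore, with $\kappa(s):=\min\{\|R\|_\infty,\frac1{4\pi s}\}$,
\begin{equation}\label{eq:bridge}
 \iint g_s(x-y)g_s(x-y')R(y-y')\,m_{r-s}(y)m_{r-s}(y')\,\dd y\,\dd y'\le\{\kappa(s)+\kappa(r-s)\}\,m_r(x)^2 .
\end{equation}

It\^o's formula and H\"older's inequality show that a continuous martingale $N$ satisfies $\|N_r\|_p^2\le N_0^2+(p-1)\int_0^r\|\frac{\dd}{\dd s}[N]_s\|_{p/2}\,\dd s$. Set
\[
 z(r):=\sup_{r'\le r}\,\sup_y\,\|\tilde u_{r'}(y)\|_{p|0}^2\,/\,m_{r'}(y)^2 .
\]
This is finite, as one sees by applying the same inequality to the Picard iterates and bounding $R$ by $\|R\|_\infty$. By $\sigma(u)\le\tilde u$, Minkowski's inequality and \eqref{eq:bridge},
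\[
 z(r)\le1+(p-1)\beta^2\Big\{z(r)\int_0^r\kappa(s)\,\dd s+\int_0^rz(s)\kappa(s)\,\dd s\Big\}.
\]
Since $\beta^2\int_0^r\kappa\le\ell(r)+C\beta^2$, the first term in braces can be absorbed on the left. Gronwall's lemma then gives $z(r)\le C$ when $\ell(r)\le q_0$. This proves (a).

The first bound in (b) follows from (a) and \eqref{eq:bridge} with $r=2S$, because $\kappa(2S-s)\le\kappa(s)\le C/(1+s)$. Integrating it gives the second.
\end{proof}

\begin{lemma}[Local regularity]\label{lem:regular}
Let $\beta\to0$, with uniformly bounded initial conditions. Let $S\ge1$ satisfy $\limsup\ell(S)<1$ and $\beta t/S\to\infty$. Suppose that $|t-t'|$, $|x-x'|^2$, $s$ and $s'$ are $O(S)$, and that $\ell(s)$ and $\ell(s')$ equal $\ell(S)+o(1)$. Then
\[
 \bbE\big|M_s(t,x)-M_{s'}(t',x')\big|\longrightarrow0 .
\]
In particular, $\bbE|u_t(x)-u_t(x')|\to0$ if $x-x'\in B$ and $\beta t\to\infty$.
\end{lemma}

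\begin{proof}
Let $S^+=S/\beta$, so that $\ell(S^+)=\ell(S)+o(1)$. By Lemma~\ref{lem:cond}(b), each of the two variables is within $o(1)$ in $L^1$ of its conditional expectation given $\cF_{t-S^+}$. These conditional expectations are the integrals of $u_{t-S^+}$ against $g_{S^+}(x-\cdot)$ and $g_{S^++t'-t}(x'-\cdot)$. The two kernels differ by $O(\sqrt\beta)$ in $L^1(\R^2)$, and $\bbE[u_r(y)]\le\|u_0\|_\infty$.
\end{proof}

\section{Local extinction: proof of Proposition~\ref{prop:extinction}}\label{sec:extinction}

Throughout this section $a\ge0$. Our goal is to show that $u_t(x)\to0$ in probability at macroscopic times.

\subsection{Convex lower bounds}
A \emph{frame} is a sequence, along which $\beta\to0$, of solutions with uniformly bounded initial conditions, points $(t,x)$ and $x'$ with $x-x'\in B$, and lags $s$. We require that $\beta t/s\to\infty$ and that $\ell(s)$ converges to a limit in $(0,1)$, called the level of the frame.

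For $q\in[0,1)$, let $\cL_q$ be the set of convex functions $G:[0,\infty)\to[0,\infty)$ with $G(0)=0$ such that, along every frame of level larger than $q$,
\begin{equation}\label{eq:lower}
 \bbE\big[\sigma(u_t(x))\,\sigma(u_t(x'))\,\big|\,\cF_{t-s}\big]\ge G(M_s)-\oP .
\end{equation}
Since all sequences are allowed, the error is uniform in the choice of points and lags. The sets $\cL_q$ increase with $q$.

\begin{lemma}\label{lem:basic}
Every convex $G$ with $0\le G\le\sigma^2$ belongs to $\cL_0$. For each $q<1$, the set $\cL_q$ has a largest element $H_q$, and
\begin{equation}\label{eq:Hupper}
 0<H_q(b)\le\frac{(b+C_0)^2}{1-q}\qquad\text{for }b>0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:cond}(a) and~\ref{lem:regular} and interpolation, $\|u_t(x)-u_t(x')\|_{2|t-s}=\oP$. We can thus replace $x'$ by $x$ in \eqref{eq:lower}, and the first claim follows from Jensen's inequality. It applies to $G(b)=\int_0^b\inf_{z'\ge z}\frac{\sigma(z')^2}{1+z'}\,\dd z$, which is positive for $b>0$.

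Next consider a frame of level $q'>q$ with $u_0\equiv b$ and $t=s/\beta^2$. By \eqref{eq:second} and Lemma~\ref{lem:second}(a), $\bbE[(M_s-b)^2]\le C\beta^2\log\frac1\beta\to0$. For the same reason, the left side of \eqref{eq:lower} has mean at most $(b+C_0)^2/(1-q')+o(1)$. Letting $q'\downarrow q$, every $G\in\cL_q$ obeys the upper bound in \eqref{eq:Hupper}.

Finally, $\cL_q$ is closed under finite maxima and, since $M_s$ is tight, under locally uniform limits. It therefore contains its supremum.
\end{proof}

We next turn \eqref{eq:lower} into a bound on the quadratic variation of $M$.

\begin{lemma}[Diffusivity across scales]\label{lem:bracket}
Let $G\in\cL_q$, and let $w\ge0$ be bounded and continuous. Consider a frame with lag $s$, and lags $s_0\le s$ with $\lim\ell(s_0)>q$. Then
\[
 \int_{s_0}^sw(M_r)\,\gamma_r\,\dd r\ \ge\ \int_{s_0}^sw(M_r)\,G(M_r)\,\dd\ell(r)-\oP .
\]
\end{lemma}

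\begin{proof}
We apply Lemma~\ref{lem:cond}(b) with $S=4s$, and we may work on the event $\{M_{8s}\le K\}$ for a fixed large $K$. Then $\int_0^s\gamma_r\,\dd r$ is tight. By Kolmogorov's criterion, $M$ is tight as a continuous function of the level $\ell(r)$.

Split $[s_0,s]$ into $O(\beta^{-2})$ blocks $[r_j,2r_j]$, where $r_j=2^js_0$. An incomplete last block is negligible. On the $j$-th block we can replace $M_r$ by $N_j:=M_{4r_j}$ inside $w$ and $G$, at a total cost $\oP$.

Set $\Gamma_j=\int_{r_j}^{2r_j}\gamma_r\,\dd r$ and $\bar\Gamma_j=\bbE[\Gamma_j|\cF_{t-4r_j}]$. For $j$ of a given parity, taken in decreasing order, the variables $w(N_j)(\Gamma_j-\bar\Gamma_j)$ are martingale differences. Their $L^{p/2}$ norms are $O(\beta^2)$. By the von Bahr-Esseen inequality, their sum has moment of order $p/2$ at most $C\beta^{p-2}\to0$. So we can replace $\Gamma_j$ by $\bar\Gamma_j$.

Now $\bar\Gamma_j$ is the integral of $\bbE[\sigma(u_{t-r}(y))\sigma(u_{t-r}(y'))|\cF_{t-4r_j}]$ against a deterministic positive measure in $(r,y,y')$. This measure has total mass $(1+o(1))(\ell(2r_j)-\ell(r_j))$. Up to an arbitrarily small fraction, it is carried by $|y-x|=O(\sqrt{r_j})$. In that region, \eqref{eq:lower} and Lemma~\ref{lem:regular} bound the integrand from below by
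\[
 G\big(M_{4r_j-r}(t-r,y)\big)-\oP=G(N_j)-\oP ,
\]
uniformly in $j,r,y,y'$. The integrand is non-negative, so each error is at most the tight variable $\max_jG(N_j)$. The integrated error is therefore $\oP$.
\end{proof}

\subsection{A supersolution}
Let $G=H_q$. Let $Y$ be the diffusion $\dd Y=\sqrt{G(Y)}\,\dd\mathsf B$ absorbed at $0$, obtained by time-changing a Brownian motion $\mathsf B$. Call $(\sfT_r)$ its semigroup. By \eqref{eq:Hupper}, $Y$ is a martingale with finite moments of all orders.

The function $\sfT_\delta G$ vanishes at $0$ and is convex. Convexity follows from Hobson's coupling argument \cite{Ho98}, which applies to any continuous strong Markov martingale on the line.

\begin{lemma}[One step]\label{lem:step}
If $q+\delta<1$, then $H_{q+\delta}\ge\sfT_\delta H_q$.
\end{lemma}

\begin{proof}
Take a frame of level $q'>q+\delta$, and lags $s_0$ with $\lim\ell(s_0)\in(q,q'-\delta)$. We apply \eqref{eq:lower} at lag $s_0$ and condition on $\cF_{t-s}$. The variable $G(M_{s_0})$ is conditionally uniformly integrable, by Lemma~\ref{lem:cond}(a) and \eqref{eq:Hupper}. Hence the left side of \eqref{eq:lower} is at least
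\[
 \bbE[G(M_{s_0})\,|\,\cF_{t-s}]-\oP .
\]

Write $M_r=M_s+\mathsf B(\int_r^s\gamma)$, where the Brownian motion $\mathsf B$ is independent of $\cF_{t-s}$. Fix $\eta>0$. Let $\tau$ be the first time at which either $M_s+\mathsf B\le\eta$ or the clock $\int_0^\cdot\dd r/G(M_s+\mathsf B_r)$ reaches $\delta$. Lemma~\ref{lem:bracket} with $w=1/\max\{G,G(\eta)\}$ shows that $\tau\le\int_{s_0}^s\gamma$ with probability tending to one. By optional stopping and convexity, for every $K$,
\[
 \bbE[G(M_{s_0})\,|\,\cF_{t-s}]\ge\E_{M_s}\big[G(Y_{\delta\wedge\tau_\eta})\wedge K\big]-\oP,
\]
where $\tau_\eta$ is the first time that $Y\le\eta$.

We also have $\E_b[G(Y_{\delta\wedge\tau_\eta})]\ge\sfT_\delta G(b)-\sfT_\delta G(\eta)$, by the Markov property. Letting $K\uparrow\infty$ and $\eta\downarrow0$ shows that $\sfT_\delta G\in\cL_{q+\delta}$.
\end{proof}

The next lemma is the key point. Its proof uses \eqref{eq:PDE} in the form $\partial_q\log H\ge\frac12\partial_b^2H$.

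\begin{lemma}[No freezing]\label{lem:diverge}
For every $b>0$ we have $\int_0^1H_q(b)\,\dd q=\infty$.
\end{lemma}

\begin{proof}
We first bound $H_q$ from below for large arguments. Fix $\eta>0$. Since $a\ge0$, there is $C_\eta$ such that the convex function $L(b):=((b-\eta)_+^2-C_\eta)_+$ satisfies $L\le\sigma^2$. Hence $L\le H_0$.

Suppose that $H_q\ge cL$. Since $L''=2$ on $\{L>0\}$, the It\^o-Tanaka formula and Jensen's inequality give
\[
 \sfT_\delta L\ge L+c\int_0^\delta\sfT_rL\,\dd r\ge(1+c\delta)L .
\]
By Lemma~\ref{lem:step}, $H_{q+\delta}\ge(c+c^2\delta)L$. Iterating and letting $\delta\downarrow0$, we get
\begin{equation}\label{eq:Hlower}
 H_q\ge\frac{L}{1-q}.
\end{equation}

Next let $\zeta\ge0$ be continuous with compact support in $(0,\infty)$. The function $I(q):=\int\zeta\log H_q$ is finite and non-decreasing. Write $G=H_q$ as before. The diffusion $Y$, killed at $0$, has a symmetric transition density $\mathsf p_r(b,z)$ with respect to $\dd z/G(z)$; see \cite{IM65}. By It\^o-Tanaka,
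\[
 \sfT_\delta G(b)-G(b)=\frac12\int_0^\delta\dd r\int\mathsf p_r(b,z)\,G''(\dd z).
\]
Therefore
\[
 \int\zeta\,\frac{\sfT_\delta G-G}{G}=\frac12\int_0^\delta\dd r\int\sfT_r\zeta(z)\,G''(\dd z).
\]
As $\delta\downarrow0$, the ratio $\sfT_\delta G/G$ decreases to one uniformly on the support of $\zeta$. By Lemma~\ref{lem:step} and Fatou's lemma, the lower right derivative of $I$ at $q$ is at least $\frac12\int\zeta\,H_q''$. As $I$ is monotone,
\begin{equation}\label{eq:log}
 I(q)-I(0)\ge\frac12\int_0^q\dd q'\int\zeta(z)\,H_{q'}''(\dd z).
\end{equation}

Fix $0<b_1<b<b_2$, and set $\varrho=(b-b_1)/(b_2-b)$. Choose for $\zeta$ the tent function on $[b_1,b_2]$ with slope $1$ before $b$ and slope $-\varrho$ after $b$. Then
\begin{align*}
 \int\zeta\,H_q''&=H_q(b_1)-(1+\varrho)H_q(b)+\varrho H_q(b_2),\\
 2\int\zeta&=b_1^2-(1+\varrho)b^2+\varrho b_2^2 .
\end{align*}
Assume by contradiction that $\int_0^1H_q(b)\,\dd q<\infty$. By \eqref{eq:Hupper}, the left side of \eqref{eq:log} is at most $C+(\int\zeta)\log\frac1{1-q}$. By \eqref{eq:Hlower}, the right side is at least $\frac12\varrho L(b_2)\log\frac1{1-q}-C$. Letting $q\uparrow1$ yields
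\[
 b^2-b_1^2\le\varrho\,\big(b_2^2-L(b_2)\big).
\]
As $b_2\to\infty$, the right side tends to $2\eta(b-b_1)$. So $b+b_1\le2\eta$, which is false for small $\eta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:extinction}}
Let $t$ be a fixed positive multiple of $T$, and let $x=x_\eps$ be arbitrary. Since $\ell(t)\to1$, any lags with limiting level in $(0,1)$ form a frame.

Fix $\eta>0$ and $N<\infty$. By Lemma~\ref{lem:diverge} there are levels $0<q_1<\dots<q_n<1$ such that $\sum_iH_{q_i}(\eta)(q_{i+1}-q_i)>N$. Each $H_q$ is non-decreasing in its argument. Applying Lemma~\ref{lem:bracket} between consecutive levels, we see that with probability tending to one either $\inf_sM_s\le\eta$ or $\int_0^t\gamma_s\,\dd s\ge N$.

Recall that $M$ is a non-negative martingale which starts from a value at most $\|u_0\|_\infty$. Stopping it at a large height $K$ gives
\[
 \bbP\Big(\int_0^t\gamma_s\,\dd s\ge N\Big)\le\frac{\|u_0\|_\infty}K+\frac{K^2}N .
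\]
Stopping it at $\eta$ gives $\bbP(\inf_sM_s\le\eta,\ M_0>\sqrt\eta)\le\sqrt\eta$. As $N$, $K$ and $\eta$ are arbitrary, we have proved
\begin{equation}\label{eq:extinct}
 \sup_x\bbE[u_t(x)\wedge1]\longrightarrow0 .
\end{equation}

Finally set $\rho(u)=\sigma(u)-u$. Then $|\rho(u)|\le C(u\wedge1)$, $\rho(u)\to a$ at infinity, and
\[
 f_{-a}(u,u')+a^2=u\,(\rho(u')-a)+u'(\rho(u)-a)+\rho(u)\rho(u').
\]
Hence, for every $\eta>0$,
\[
 |f_{-a}(u,u')+a^2|\le\eta(u+u')+C_\eta(u\wedge1+u'\wedge1)+C|u-u'| .
\]
The expectation of the right side is always bounded. By \eqref{eq:extinct} and Lemma~\ref{lem:regular}, it is at most $2\eta\|u_0\|_\infty+o(1)$ at positive macroscopic times. \qed

\section{Proof of Proposition~\ref{prop:coupling}}\label{sec:coupling}

\subsection{Setup}
Now $a<0$, $u_0\equiv1$ and $k=\min\{|a|,1\}$. The law of $u_t$ is invariant under translations. Put
\[
 \rho(u):=\sigma(u)-(u-k),\qquad F(t,y):=\bbE\big[f_k(u_t(0),u_t(y))\big].
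\]
The positive part $\rho_+$ is bounded and vanishes at infinity. Since $0\le\sigma(u)\le u-k+\rho_+(u)$, for every $\eta>0$ we have
\begin{equation}\label{eq:onesided}
 f_k(u,u')\le u\rho_+(u')+u'\rho_+(u)+C\le\eta(u+u')+C_\eta+C|u-u'| .
\end{equation}
In particular $F\le C_1$, for a constant $C_1$ which we may take large. We fix $\lambda=\Lambda/T$, with $\Lambda$ a large constant. The transforms below are finite by \eqref{eq:second} and Lemma~\ref{lem:second}(b).

\subsection{The sign of the error}

\begin{lemma}\label{lem:sign}
We have $\limsup_{\eps\downarrow0}\,\la R,\hat F\ra\le0$.
\end{lemma}

\begin{proof}
Suppose that $\la R,\hat F\ra\ge4c>0$ along a subsequence. Fix $q_0\in(\frac12,1)$. Consider the geometric sequence of lags $s_{j-1}=(1-\beta)s_j$ whose levels fill $[\frac12,q_0]$. Consecutive levels differ by $(1+o(1))\beta^3/4\pi$. The largest lag $\bar s$ satisfies $\lambda\bar s\to0$. For $t\ge2\bar s$ and $M_s=M_s(t,0)$, define
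\[
 \Delta_j:=M_{s_{j-1}}-M_{s_j},\qquad\cG_j:=\{M_{s_j}\le K,\ M_{2s_j}\le K\},
\]
where $K$ will be chosen depending on $c$ but not on $q_0$. We estimate $\sum_j\bbE[\Delta_j^2\,\ind_{\cG_j}]$ in two ways.

\smallskip
\emph{Upper bound.} Let $\Psi$ be the convex function with $\Psi(0)=\Psi'(0)=0$ and $\Psi''=2\cdot\ind_{[0,K+1]}$. Then
\[
 \Psi(M_{s_{j-1}})-\Psi(M_{s_j})-\Psi'(M_{s_j})\Delta_j\ge(\Delta_j^2-|\Delta_j|^p)\,\ind_{\cG_j}.
\]
By Lemma~\ref{lem:cond}(b), $\bbE[|\Delta_j|^p\ind_{\cG_j}]=O(\beta^{3p/2})$ for some $p>2$, and there are $O(\beta^{-3})$ indices. Since $\bbE[\Psi(u_t(0))]\le2(K+1)$, we get, uniformly in $t$,
\begin{equation}\label{eq:budget}
 \sum_j\bbE[\Delta_j^2\,\ind_{\cG_j}]\le2(K+1)+o(1).
\end{equation}

\smallskip
\emph{Lower bound.} Write $s=s_j$ and $s'=s_{j-1}$. Apply Proposition~\ref{prop:duality} on the time interval $[t-s,t-s']$, with $\varphi=g_{s'}$, $Y=\ind_{\cG_j}$ and $\Phi(y,z)=y^2$. At the final time, $D$ equals $\bbE[\{(M_s-k)^2+\Delta_j^2\}\ind_{\cG_j}]$. At the initial time it is at least $\bbE[(M_s-k)^2\ind_{\cG_j}]$, by Jensen's inequality in the noise that drives $\psi$.

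We have $\bbP(\cG_j^c)\le2/K$. So \eqref{eq:onesided} and Lemma~\ref{lem:regular} give
\[
 \bbE[f_k\ind_{\cG_j^c}]\le2\eta+2C_\eta/K+o(1)\le c,
\]
if we choose first $\eta$ and then $K$. Using \eqref{eq:FK}, we obtain
\begin{equation}\label{eq:varlower}
 \bbE[\Delta_j^2\,\ind_{\cG_j}]\ge\beta^2\int_0^{\beta s}\dd r\int R(y)\,\omega_r(y)\,\big\{F(t-s'-r,y)-c\big\}\,\dd y,
\end{equation}
where $\omega_r(y):=\E_y[\rme^{A_r}g_{2s'}(X_r)]$.

By It\^o's formula, $\E_y[\rme^{A_r}|X_r|^2]\le C(1+r)\,e_r(y)$ for $y\in B$. Hence $\omega_r(y)=(1+o(1))\,e_r(y)/(4\pi s)$ for $r\le\beta s$. By Lemma~\ref{lem:second}(a),
\[
 \omega_r(y)\le\frac{1+o(1)}{4\pi s\,(1-\ell(s))}\quad\text{for }r\le\beta s,\qquad\text{with equality for }r\in[\beta^2s,\beta s].
\]

We now integrate \eqref{eq:varlower} against $\lambda\rme^{-\lambda t}\,\dd t$ over $t\ge2\bar s$, a measure of mass $1-o(1)$. Write $F=C_1-F_1$, where $F_1\ge0$. The integral of $F_1(t-s'-r,y)$ is at most $\hat F_1(y)$. So the right side of \eqref{eq:varlower} integrates to at least
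\[
 \frac{\beta^3}{4\pi(1-\ell(s))}\Big\{(1-o(1))(C_1-c)-(1+o(1))\la R,\hat F_1\ra\Big\}\ge\frac{2c\,\beta^3}{4\pi(1-\ell(s))},
\]
because $\la R,\hat F_1\ra\le C_1-4c$. Summing over $j$ and comparing with \eqref{eq:budget}, we find
\[
 2c\int_{1/2}^{q_0}\frac{\dd q}{1-q}\le2(K+1).
\]
This is false for $q_0$ close to one.
\end{proof}

\subsection{Conclusion}
The difference $u-w$ starts from zero and has noise coefficient
\[
 \sigma(u)-(w-k)=(u-w)+\rho(u).
\]
Let $d(t,y)$ and $h(t,y)$ be the two-point functions, at distance $y$, of $u_t-w_t$ and of this coefficient. Both are positive definite in $y$. Hence $|h(t,y)|\le h(t,0)$ and $\la R,h(t,\cdot)\ra\ge0$. The It\^o isometry gives $\hat d=\beta^2(\lambda-\Delta)^{-1}(R\hat h)$.

Expanding the product, and marking values at the second point with a prime,
\[
 h-d=\bbE\big[f_k(u,u')-(w-k)\rho(u')-(w'-k)\rho(u)\big]\le F .
\]
Indeed, $w-k=(1-k)v$ vanishes if $k=1$. If $k<1$, it is non-negative, and $\rho\ge0$ by \eqref{eq:above}. By \eqref{eq:green} we deduce that, for $y\in B$,
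\[
 \hat h(y)\le\ell(1/\lambda)\,\la R,\hat h\ra+C\beta^2\hat h(0)+\hat F(y).
\]
Taking $y=0$ shows that $\hat h(0)\le2\la R,\hat h\ra+2C_1$. Integrating against $R$ then gives
\[
 \big(1-\ell(1/\lambda)-C'\beta^2\big)\la R,\hat h\ra\le\la R,\hat F\ra+C'\beta^2\le o(1),
\]
by Lemma~\ref{lem:sign}. For large $\Lambda$, the factor on the left is at least a constant times $\beta^2\bar\Theta$, by \eqref{eq:level}. Since $\beta^2\bar\Theta\to0$, we conclude that $\bar\Theta\beta^2\hat h(0)\to0$.

In macroscopic variables, the It\^o isometry finally yields
\[
 \bbE\big[\la u_t-w_t,\varphi\ra^2\big]\le\beta^2\|\varphi\|_2^2\int_0^th(sT,0)\,\dd s\le\frac{\rme^{\Lambda t}}\Lambda\,\|\varphi\|_2^2\,\beta^2\hat h(0)=o(1/\bar\Theta).
\]
This proves Proposition~\ref{prop:coupling}. \qed

\appendix
\section{Proof of Proposition~\ref{prop:duality}}\label{app}

Here $\eps$ is fixed. Let $s<s+\delta\le t$, and condition on $u$ up to time $s$ and on $\psi$ up to time $t-s-\delta$. By the mild formulation, the two processes
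\[
 r\mapsto\la u_{s+r}-k,\,P_{\delta-r}\psi_{t-s-\delta}\ra,\qquad r\mapsto\la P_{\delta-r}(u_s-k),\,\psi_{t-s-\delta+r}\ra
\]
are continuous martingales on $[0,\delta]$ with the same initial value. Their final values are the first arguments of $\Phi$ in $D(s+\delta)$ and in $D(s)$, respectively.

We apply It\^o's formula to $\Phi$ along each of them. Along the first, the second argument of $\Phi$ stays equal to $[\cM^\eps]_{t-s-\delta}$. Along the second, it is $[\cM^\eps]_{t-s-\delta+r}$.

For fixed $\eps$, the fields $u$ and $\psi$ have bounded moments of all orders on bounded time intervals. They are continuous in every $L^p$ at positive times, and the moments of $\psi$ have Gaussian decay in space. The stochastic integrals therefore have mean zero. Up to $o(\delta)$, the two expected increments are
\begin{gather*}
 \delta\,\bbE\Big[Y\int\tfrac12\,\partial_1^2\Phi\cdot\sigma(u_s(x))\,\sigma(u_s(x'))\,\nu_{t-s}(\dd x,\dd x')\Big],\\
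 \delta\,\bbE\Big[Y\int\Big\{\tfrac12\,\partial_1^2\Phi\cdot(u_s(x)-k)(u_s(x')-k)+\partial_2\Phi\Big\}\,\nu_{t-s}(\dd x,\dd x')\Big].
\end{gather*}
Their difference is $D(s+\delta)-D(s)+o(\delta)$, which gives \eqref{eq:duality}. The argument only uses the equation for $\psi$ on $[t-s-\delta,t-s]$, so it also applies between the times at which test functions are added. \qed

\end{document}
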